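# The lattice point problem for smooth convex bodies in dimension six and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K\subset\mathbb R^d$ be a convex body with smooth boundary of positive curvature. We prove that $RK$ contains $|K|R^d+O(R^{d-2})$ lattice points when $d\ge6$, uniformly under translations. This is the conjectured bound, and both the exponent and the range of dimensions are best possible. We also improve the known exponents for $d=4,5$. For $d\geq7$ we obtain a further power saving for every real-analytic body other than an ellipsoid. As an application, we obtain the optimal remainder in the generalised circle problem of Lagacé and Parnovski, for arbitrary smooth convex bodies, in a range of dimensions.

## 1. Introduction

A *smooth convex body* is a compact convex set $K\subset\mathbb R^d$ whose boundary is a $C^\infty$ hypersurface with everywhere positive Gaussian curvature. Put
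$$P_K(R,z)=\#\big(\mathbb Z^d\cap(RK+z)\big)-|K|R^d,\qquad P_K^*(R)=\sup_{z\in\mathbb R^d}|P_K(R,z)|.$$
In spectral terms, $P_K$ is the Weyl remainder of a translation-invariant operator on the torus, and $z$ is the quasimomentum.

### Previous results

The standard conjecture is that $P_K(R,0)=O(R^{d-2})$ for $d\ge5$ and $P_K(R,0)=O(R^{d-2+\varepsilon})$ for $d=3,4$; see [Mü], [Gu]. It is listed as open in the recent survey [Sch, Conjecture 2]. The ball shows that the exponent $d-2$ cannot be lowered.

For ellipsoids, the bound $O(R^{d-2})$ was proved by Bentkus and Götze [BG] for $d\ge9$ and by Götze [Gö] for $d\ge5$. Chamizo [Ch] obtained it for bodies of revolution with $d\ge6$.

For general bodies, the known bounds have the form $O(R^{d-2+\vartheta(d)})$ with $\vartheta(d)>0$ in every dimension. Hlawka [Hl] obtained $\vartheta(d)=2/(d+1)$. After work of Krätzel and Nowak (see [IKKN]) and Müller [Mü], the best exponent is due to Guo [Gu]:
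$$\vartheta(d)=\frac{d^2+3d+8}{d^3+d^2+5d+4}\qquad(d\ge4).$$
In particular $\vartheta(4)=9/26$, $\vartheta(5)=48/179$ and $\vartheta(6)=31/143$.

### New results

**Theorem 1.** *For every smooth convex body $K\subset\mathbb R^d$ and $R\ge1$,*
$$P_K^*(R)\ll_K\begin{cases}R^{d-2},&d\ge6,\\ R^{3+1/8},&d=5,\\ R^{2+2/7},&d=4.\end{cases}$$

For $2\le d\le4$ the bound $O(R^{d-2})$ fails for the ball [IKKN]. It also fails for some bodies when $d=5$. The following example is a smooth variant of the paraboloids of Chamizo and Pastor [CP].

**Proposition 2.** *There is a smooth convex body $K\subset\mathbb R^5$ with $P_K(R,0)=\Omega(R^3\log\log R)$.*

Thus **the bound $O(R^{d-2})$ holds for all smooth convex bodies in $\mathbb R^d$ if and only if $d\ge6$.** We do not settle whether $O(R^{d-2+\varepsilon})$ holds for $d=3,4,5$.

The next theorem shows that the order $R^{d-2}$ is exceptional. Let $h(\xi)=\max_{x\in K}x\cdot\xi$ be the support function of $K$. Call a direction $\omega$ *degenerate* if the trilinear form $h'''(\omega)$ vanishes on some hyperplane through the origin.

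**Theorem 3.** *Let $d\ge7$ and let $K$ be a smooth convex body.*

1. *If the degenerate directions have measure zero, then $P_K^*(R)=o(R^{d-2})$.*
2. *If $\partial K$ is real-analytic and is not an ellipsoid, then $P_K^*(R)\ll R^{d-2-c}$ for some $c=c(K)>0$.*

Lagacé and Parnovski [LP] replace the lattice by the family of planes $\mathbb Z^k\times\mathbb R^l$. For $K\subset\mathbb R^{k+l}$ the remainder is
$$\Delta_K(R,z)=\operatorname{vol}_l\big((RK+z)\cap(\mathbb Z^k\times\mathbb R^l)\big)-|K|R^{k+l}.$$
For the ball and $k>l+1$ they prove $\Delta_K\ll R^{k+l-2k/(k-l+1)}$, and they ask for the optimal bound. The ball can also be treated by the classical circle method. Our result applies to all smooth convex bodies.

**Theorem 4.** *Let $l\ge1$ and $k\ge l+6$. For every smooth convex body $K\subset\mathbb R^{k+l}$ we have $\sup_z|\Delta_K(R,z)|\ll R^{k-2}$. For the ball this cannot be improved to $o(R^{k-2})$.*

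### Method

After Poisson summation, one must save a factor $R$ in sums such as $\sum_{|m|\asymp R}e(Rh(m))$. On boxes of side $V=R^{1/3}$ the phase is essentially quadratic. The sum over a box is then controlled by the height of a symplectic lattice attached to the Hessian of the phase.

Averaging this height along a ray is the $SL_2(\mathbb R)$ average used for quadratic forms in [Gö] and [BGHM]. It saves only $V^2$. The main new observation is that the kernel of the Hessian is the radial direction, and so turns when the ray turns. This saves one more factor $V$, with no nondegeneracy assumption on third derivatives. The total saving is $V^3=R$.

We use the height inequalities of Eskin, Margulis and Mozes [EMM], with rank-dependent exponents in the spirit of Benoist and Quint [BQ]. Dimension six and Theorem 3 also require a description of the extremal subspaces.

**Conventions.** We write $e(x)=e^{2\pi ix}$. Implied constants, and the positive constants $c,C$, depend only on $K$ (or $h$) and on fixed cutoff functions, unless indicated otherwise.

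## 2. A mean value theorem and exponential sums

Let $d\ge4$. We use only that $h$ is smooth on $\mathbb R^d\setminus\{0\}$ and positively homogeneous of degree one, and that $H=h''$ is positive semidefinite of rank $d-1$. Homogeneity gives
$$H(\omega)\omega=0,\qquad H(\omega/t)=tH(\omega),\qquad h'''(\omega)(\omega,x,x)=-x\cdot H(\omega)x.\tag{1}$$

Let $\Sigma=\partial[-1,1]^d$ and $\mathcal D=[1,2]\times\Sigma$, with Lebesgue measure. For $\omega\in\Sigma$, let $\kappa(\omega)$ be the minimum over hyperplanes $N\ni0$ of the norm $\|h'''(\omega)|_N\|$ of the restricted trilinear form. Put
$$\epsilon(V)=V^{-1/20}+\big|\{\omega\in\Sigma:\kappa(\omega)\le V^{-1/20}\}\big|.$$
This is a nonincreasing function of $V\geq 1$.

Equip $\mathbb R^d\times\mathbb R^d$ with the symplectic form $x\cdot y'-x'\cdot y$. For $V>0$ and a symmetric matrix $A$, define the symplectic maps
$$g_V(x,y)=(x/V,Vy),\qquad u(A)(x,y)=(x,y+Ax).$$
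For a lattice $\Lambda\subset\mathbb R^{2d}$, let $\alpha(\Lambda)$ be the maximum of $1/\operatorname{covol}(L)$ over subgroups $L\subset\Lambda$. Covolumes are taken in the real span, and $\operatorname{covol}(0)=1$.

If $\lambda_i$ are the successive minima of $\Lambda$, then a ball of radius $\rho\ge1$ contains $\ll\prod_i(1+\rho/\lambda_i)\ll\rho^{2d}\alpha(\Lambda)$ points of $\Lambda$. Hence
$$\sum_{v\in\Lambda}(1+|v|)^{-2d-1}\ll\alpha(\Lambda).\tag{2}$$

The following theorem is proved in Sections 4–6.

**Theorem 5.** *Let $\mu=\max(0,d/2-3)$. Uniformly for $\lambda,V\ge1$,*
$$\int_{\mathcal D}\alpha\big(g_Vu(\lambda tH(\omega))\mathbb Z^{2d}\big)^{1/2}\,dt\,d\omega\ll V^\mu.$$
*If $d\ge7$, the right side may be multiplied by $\epsilon(V)^c$.*

**Corollary 6.** *Let $a$ range over a bounded subset of $C_c^\infty(\mathbb R^d\setminus\{0\})$. Let $R,M\ge1$, $z\in\mathbb R^d$ and $V=(M^2/R)^{1/3}$. Then*
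$$\mathcal S:=\sum_{m\in\mathbb Z^d}a(m/M)\,e(Rh(m)+z\cdot m)\ll(1+M/R)^{d/2}M^dV^{-\min(3,d/2)}.$$
*If $d\ge7$ and $V\ge1$, the right side may be multiplied by $\epsilon(V)^c$.*

*Proof.* The bound is trivial if $V<1$, so assume $1\le V\le M$. Fix a smooth function $\psi$ with integral one and sufficiently small support near $0$. Then $\mathcal S=V^{-d}\int\mathcal S_x\,dx$, where $\mathcal S_x$ is the sum with the extra weight $\psi((m-x)/V)$. Only points $x$ with $|x|\asymp M$ contribute.

Expand the phase to second order at $x$, and put $A_x=RH(x)$. Since $RM^{1-j}V^j\le1$ for $j\ge3$, the remainder has bounded derivatives as a function of $(m-x)/V$. Therefore
$$\mathcal S_x=\sum_m w_x\Big(\frac{m-x}V\Big)\,e\big(\tfrac12m\cdot A_xm+\ell_x\cdot m\big),$$
where $\ell_x\in\mathbb R^d$ and $w_x$ lies in a bounded subset of $C_c^\infty(\mathbb R^d)$. Square this sum, write the two variables as $m+n$ and $m$, and apply Poisson summation in $m$. By (2),
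$$|\mathcal S_x|^2\ll V^d\sum_{|n|\ll V}\ \sum_{n'\in\mathbb Z^d}(1+V|A_xn+n'|)^{-2d-1}\ll V^d\alpha\big(g_Vu(A_x)\mathbb Z^{2d}\big).$$

Cover the range of $x$ by boundedly many shells $x=2^jM\omega/t$ with $(t,\omega)\in\mathcal D$. On each shell $A_x=\lambda tH(\omega)$ with $\lambda\asymp R/M$. Thus $\mathcal S$ is bounded by $M^dV^{-d/2}$ times a bounded sum of integrals as in Theorem 5.

If $\lambda<1$, put $q=\lceil1/\lambda\rceil$. The map $(x,y)\mapsto(x,qy)$ sends $g_Vu(A)\mathbb Z^{2d}$ into $g_Vu(qA)\mathbb Z^{2d}$ and multiplies covolumes by at most $q^d$. We may therefore replace $\lambda$ by $q\lambda$, at the cost of a factor $q^{d/2}$. Theorem 5 now gives the result. ∎

## 3. Deduction of the main results

We may assume that $0$ is an interior point of $K$ and that $R$ is large. We use the standard stationary phase formula
$$\widehat{1_K}(\xi)=b_+(\xi)e(-h(\xi))+b_-(\xi)e(h(-\xi)),\qquad \partial^\gamma b_\pm(\xi)\ll_\gamma|\xi|^{-(d+1)/2-|\gamma|},\tag{3}$$
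valid for $|\xi|\ge1$ [Hö, §7.7]. Corollary 6 applies to both phases, after conjugation or the substitution $m\mapsto-m$.

### Proof of Theorem 1

Let $\varphi\ge0$ be smooth, of integral one, and supported in $K\cap(-K)$. For $X\ge1$ put $\varphi_X(x)=X^d\varphi(Xx)$. By convexity,
$$1_{(R-1/X)K}*\varphi_X\le1_{RK}\le1_{(R+1/X)K}*\varphi_X.$$
Apply Poisson summation to the outer functions. Insert (3) and a smooth dyadic partition of the nonzero frequencies. Corollary 6 and the rapid decay of $\widehat\varphi$ give
$$P_K^*(R)\ll\frac{R^{d-1}}X+\sum_{M=1,2,4,\dots}(RM)^{\frac{d-1}2}\Big(\frac R{M^2}\Big)^{\min(1,d/6)}\frac{(1+M/R)^{d/2}}{(1+M/X)^{10d}}.\tag{4}$$

For $d\ge6$, the product of the first two factors in the sum is $R^{d-2}(M/R)^{(d-5)/2}$. Taking $X=R$ gives $O(R^{d-2})$.

For $d=4,5$, that product is $R^{(4d-3)/6}M^{(d-3)/6}$. Taking $X=R^{(2d-3)/(d+3)}$ gives $O(R^{d-2+(6-d)/(d+3)})$. ∎

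### Proof of Theorem 3

Take $X=DR$ in (4), where $D\ge1$. The terms with $M\le R^{7/8}$ contribute $O(R^{d-2-1/8})$. In the remaining terms $V\ge R^{1/5}$, so the last assertion of Corollary 6 gives
$$P_K^*(R)\ll R^{d-2}\big(D^{-1}+R^{-1/8}+D^d\epsilon(R^{1/5})^c\big).$$
Optimising $D$, and decreasing $c$, we obtain
$$P_K^*(R)\ll R^{d-2}\epsilon(R^{1/5})^{c}.\tag{5}$$
Since $\epsilon(V)\to|\{\kappa=0\}|$, part 1 follows.

For part 2, note that $h$ is real-analytic. Let $f$ be its restriction to the affine hyperplane containing a face of $\Sigma$. Then $f''$ is positive definite. Let $\mathcal C$ be the trace-free part of $f'''$ with respect to $f''$. Up to a nonzero factor, $\mathcal C$ is the Fubini–Pick cubic form of the graph of $f$.

For $x$ parallel to the face and $w=x+s\omega$, (1) gives
$$h'''(\omega)(w,w,w)=f'''(x,x,x)-3sf''(x,x).$$
If $\kappa(\omega)$ is small, a minimising hyperplane is uniformly transverse to $\omega$, by Lemma 9 below. It is thus given by $s=\ell(x)$ with $\ell$ a bounded linear form. Taking trace-free parts removes the last term. Hence $\|\mathcal C(\omega)\|\ll\kappa(\omega)$, and this inequality is trivial when $\kappa(\omega)$ is not small.

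Suppose that $\mathcal C$ vanishes identically on a face. The Maschke–Pick–Berwald theorem [NS, Chapter II] says that a connected nondegenerate hypersurface with vanishing cubic form lies in a quadric. By homogeneity and analytic continuation, the graph of $h$ then lies in a quadratic cone. So the compact hypersurface $\{h=1\}$ is an ellipsoid. It bounds the polar body of $K$, so $K$ is an ellipsoid too.

Otherwise $\|\mathcal C\|^2$ is a nonzero analytic function near each face. By the standard sublevel estimate for analytic functions, $|\{\|\mathcal C\|\le\eta\}|\ll\eta^c$. Hence $\epsilon(V)\ll V^{-c}$, and (5) proves part 2. ∎

### Proof of Theorem 4

The function $\Delta_K(R,\cdot)$ depends only on the first $k$ coordinates, and is continuous and $\mathbb Z^k$-periodic. It has mean zero, and its other Fourier coefficients are $R^{k+l}\widehat{1_K}(-Rm,0)$. The function $h(\cdot,0)$ is the support function of the projection $K'\subset\mathbb R^k$ of $K$, which is a smooth convex body.

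By (3), the dyadic piece of $\Delta_K$ at frequency $M$ is bounded by two terms of the form
$$R^{(k+l-1)/2}M^{-(k+l+1)/2}|\mathcal S|,$$
with $\mathcal S$ as in Corollary 6 for $K'$. For $M\le R$ this is $\ll R^{k-2}(M/R)^{(k-l-5)/2}$, and these bounds sum to $O(R^{k-2})$.

For $M>R$, apply Poisson summation to $\mathcal S$. The usual wave kernel estimate (stationary phase in the angular variables, then integration by parts in the radial variable) gives
$$\mathcal S\ll M^k(MR)^{-(k-1)/2}\sum_{n\in\mathbb Z^k}\big(1+M\operatorname{dist}(n-z,R\,\partial K')\big)^{-k-1}.$$
By Theorem 1, for $j\ge1$ there are $O(j^kR^{k-2})$ points $n$ for which this distance is at most $j/R$. So the last sum is $O(R^{k-2})$. The dyadic piece is therefore $\ll R^{k-2}(R/M)^{l/2}$, and these bounds also sum to $O(R^{k-2})$.

For the unit ball,
$$\Delta_K(\sqrt y,0)=c_l\int(y-s)_+^{l/2}\,d\nu(s),$$
where $\nu$ is the image under $x\mapsto|x|^2$ of counting measure on $\mathbb Z^k$ minus Lebesgue measure. Fix a nonzero $\varphi\ge0$ in $C_c^\infty(0,1)$. Write $\varphi(s)=c_l\int(y-s)_+^{l/2}\psi(y)\,dy$. Here $\psi$ is a multiple of a Weyl fractional derivative of $\varphi$, so it is integrable and supported in $(-\infty,1]$. For positive integers $j$,
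$$-\int_0^\infty\psi(y-j)\Delta_K(\sqrt y,0)\,dy=-\int\varphi(s-j)\,d\nu(s)\asymp j^{k/2-1},$$
because $|n|^2$ never lies in $(j,j+1)$. This excludes $\Delta_K(R,0)=o(R^{k-2})$. ∎

### Proof of Proposition 2

Choose a smooth function $\chi$ that vanishes on $(-\infty,4]$, has $\chi''>0$ on $(4,\infty)$, and grows superlinearly. The set
$$K_0=\{(x,s)\in\mathbb R^4\times\mathbb R:\ |x|^2-s+\chi(s)\le0\}$$
is a smooth convex body, since the Hessian of its defining function is positive definite on every tangent space. Put $K=K_0-(0,1)$, which has $0$ as an interior point.

Let $R$ be the product of the odd primes up to a large bound. If $x\in\{0,\dots,R-1\}^4$ and $R$ divides $|x|^2$, then $(x,|x|^2/R-R)$ is a lattice point on $\partial(RK)$. A sum of four squares has $p^3+p^2-p$ zeros modulo an odd prime $p$. So the number of these points is
$$R^3\prod_{p\mid R}(1+p^{-1}-p^{-2})\gg R^3\log\log R.$$
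The function $P_K(\cdot,0)$ jumps by at least this amount at $R$. ∎

## 4. One isotropic subspace on one cell

We now begin the proof of Theorem 5. We may assume that $V$ is a power of two. The scales $W,T,S\ge1$ below are also powers of two. All estimates are uniform in $\lambda\geq1$.

### Notation

For $p=(t,\omega)\in\mathcal D$ and a primitive subgroup $L\subset\mathbb Z^{2d}$, put
$$A(p)=\lambda tH(\omega),\qquad \Lambda(W,p)=g_Wu(A(p))\mathbb Z^{2d},\qquad |L|_{W,p}=\operatorname{covol}\big(g_Wu(A(p))L\big).$$
Write $\alpha(W,p)=\alpha(\Lambda(W,p))$. Reducing $A(p)$ modulo integer matrices shows that $\alpha(1,p)\ll1$. Hence
$$\alpha(W,p)\ll W^d.\tag{6}$$

Let $r=r(W)$ be the power of two with $\frac12<\lambda W^2r\le1$. Divide $\mathcal D$ into dyadic cubes $Q=I\times Y$ of side $r$, called *$W$-cells*. Let $p_Q$ be the centre of $Q$. The symbols $\mathbb P$ and $\mathbb E$ refer to normalised measure on $Q$, or on the factor indicated by a subscript.

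For $p\in Q$,
$$g_{TW}u(A(p))=g_T\,u(B_p)\,g_Wu(A(p_Q)),\qquad B_p=W^2\big(A(p)-A(p_Q)\big),\qquad\|B_p\|\ll1.$$
In particular, $|L|_{W,p}$ changes by a bounded factor when $p$ moves within a $W$-cell or when $W$ is doubled. Note also that
$$B_p-B_{p'}=\lambda W^2\big(tH(\omega)-t'H(\omega')\big),\qquad\lambda W^2\asymp1/r.\tag{7}$$

We shall repeatedly use the following elementary fact. Suppose a hyperplane $N$ has a unit normal $\nu$ with $|\nu\cdot\omega|\gg1$. Then $H(\omega)$ is uniformly positive definite on $N$, and every $b\perp\omega$ has orthogonal projection to $N$ of length $\asymp|b|$. This applies to the coordinate hyperplane $\Pi$ parallel to $Y$.

Fix $Q$ and an isotropic $L$ of rank $k\geq1$. Let $E$ be the real span of $g_Wu(A(p_Q))L$. Define
$$\Gamma_p:E\to\mathbb R^d,\qquad\Gamma_p(x,y)=y+B_px.$$
Let $s_1(p)\ge\dots\ge s_k(p)$ be its singular values, and put $\sigma_i(\omega)=\min_{t\in I}s_i(t,\omega)$.

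For $v=(x,y)\in E$ we have $|v|\asymp|x|+|\Gamma_pv|$. In particular, $|x|\gg1$ if $v$ is a unit vector and $|\Gamma_pv|$ is small. Also
$$|g_Tu(B_p)v|^2\asymp T^{-2}\big(|v|^2+T^4|\Gamma_pv|^2\big).$$
Taking determinants gives
$$|L|_{TW,p}\asymp|L|_{W,p_Q}\,T^{-k}\prod_{i=1}^k\big(1+T^2s_i(p)\big).\tag{8}$$
Finally, since $E$ is isotropic, all $v=(x,y)$ and $v'=(x',y')$ in $E$ satisfy
$$x'\cdot(B_p-B_{p'})x=x'\cdot\Gamma_pv-x\cdot\Gamma_{p'}v'.\tag{9}$$

### Sublevel estimates

**Lemma 7.** *For all $s>0$:*

(a) *if $k\ge2$, then $\mathbb P_t(s_{k-1}(t,\omega)\le s)\ll s$ for every $\omega\in Y$;*

(b) *if $k\ge2$, then $\mathbb P_\omega(\sigma_1\le s)\ll s$;*

(c) *if $k<d$, then $\mathbb P(s_k\le s)\ll s^{1/3}$.*

*Proof.* We may assume that $s$ is small. Fix $\omega$ and $\eta>0$. Let $I_\eta$ be the set of $t$ for which some unit vector $v=(x,y)\in E$ has $|\Gamma_{(t,\omega)}v|\le s$ and $\operatorname{dist}(x,\mathbb R\omega)\ge\eta$. We claim that
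$$\mathbb P_t(I_\eta)\ll s/\eta^2.\tag{10}$$

Take $t_1,\dots,t_d\in I_\eta$, with corresponding vectors $x_1,\dots,x_d$. The matrix $(x_i\cdot H(\omega)x_j)$ has diagonal entries $\gg\eta^2$. By (7) and (9), its other entries are $\ll rs/|t_i-t_j|$. It is singular, because $H(\omega)$ has rank $d-1$. So the $t_i$ cannot be pairwise $Crs/\eta^2$-separated when $C$ is large. Hence $I_\eta$ is covered by $d-1$ intervals of length $O(rs/\eta^2)$, proving (10).

(a) If $s_{k-1}\le s$, then $|\Gamma_pv|\le s|v|$ on a two-dimensional subspace of $E$. That subspace contains a unit vector with $x\perp\omega$. Apply (10) with $\eta\asymp1$.

(b) If the set in question is nonempty, fix $p'=(t',\omega')$ with $s_1(p')\le s$. Choose a unit vector $(x,y)\in E$ with $x\perp\omega'$, and put $b=H(\omega')x$. Then $|b|\asymp1$ and $b\perp\omega'$.

If also $s_1(t,\omega)\le s$, then (7) gives
$$|tH(\omega)x-t'b|\ll rs.$$
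Take the scalar product with $\omega$. Since $H(\omega)\omega=0$, we obtain
$$|(\omega-\omega')\cdot b|=|\omega\cdot b|\ll rs.$$
The projection of $b$ to $\Pi$ has length $\asymp1$. So $\omega$ lies in a fixed slab in $Y$ of width $O(rs)$.

(c) Put $\eta=s^{1/3}$. By (10), it suffices to consider points $p$ for which some unit vector $v\in E$ has $|\Gamma_pv|\le s$ and $x=a\omega+O(\eta)$. Here $|a|\asymp1$, so $(\omega,-B_p\omega)$ lies within $O(\eta)$ of $E$.

Write $p_Q=(t_0,\omega_0)$ and $\omega=\omega_0+rw$, where $w$ ranges over the centred unit cube of $\Pi$. By (1),
$$(\omega,-B_p\omega)=\big(\omega_0+rw,\ b_0H(\omega_0)w\big),\qquad b_0=\lambda W^2rt_0\asymp1.$$
The linear map $(a,w)\mapsto(a\omega_0+rw,b_0H(\omega_0)w)$ on $\mathbb R\times\Pi$ changes lengths by bounded factors. Its image has dimension $d>k$, so it contains a unit vector $n\perp E$. Then $n\cdot(\omega,-B_p\omega)$ is an affine function of $w$ whose largest coefficient has size $\asymp1$. Such a function is $O(\eta)$ with probability $O(\eta)$. ∎

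**Lemma 8.** *For $0.45\le\beta\le0.55$,*
$$\mathbb E\,|L|_{TW,p}^{-\beta}\ll T^{\mu_k(\beta)}|L|_{W,p_Q}^{-\beta},\qquad\mu_k(\beta)=\begin{cases}-1/10,&1\le k\le4,\\(k-2)\beta-2,&k\ge5.\end{cases}$$

*Proof.* Put $\delta=T^{-2}$ and $\Phi=\prod_i(1+s_i/\delta)^{-\beta}$. By (8), we must bound $T^{k\beta}\,\mathbb E\Phi$.

If $k=1$, Lemma 7(c) gives $\mathbb E\Phi\ll\delta^{1/3}$. The resulting exponent of $T$ is $\beta-2/3<-1/10$.

If $k=2$, use $\Phi\le(\delta/\sigma_1)^\beta(\delta/s_2)^{1/10}$. By Lemma 7(b,c), the functions $\sigma_1^{-3\beta/2}$ and $s_2^{-3/10}$ have bounded means. Hölder's inequality gives $\mathbb E\Phi\ll\delta^{\beta+1/10}$, and the exponent is $-1/5$.

If $k=3$ or $4$, use $\Phi\le(\delta/\sigma_1)^\beta(\delta/s_{k-1})^{0.45(k-2)}$. Integrate in $t$ by Lemma 7(a), and then in $\omega$ by Lemma 7(b). The exponent is $(k-2)(\beta-0.9)<-1/10$.

If $k\ge5$, use $\Phi\le(\delta/\sigma_1)^\beta(1+s_{k-1}/\delta)^{-3\beta}$. Since $3\beta>1$, the same two integrations give $\mathbb E\Phi\ll\delta^{1+\beta}$. ∎

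## 5. Lagrangians with extremal growth

In this section $d\ge6$ and $L$ is Lagrangian, that is, isotropic of rank $d$. Since $\mu_d(1/2)=\mu$, Lemma 8 gives
$$G:=T^{-\mu}\,|L|_{W,p_Q}^{1/2}\ \mathbb E\,|L|_{TW,p}^{-1/2}\ll1.\tag{11}$$
We now describe when $G$ can fail to be small. This is needed only for $d=6$ and for Theorem 3.

**Lemma 9.** *Let $\omega\in\Sigma$, and let $N,N'$ be hyperplanes with unit normals $\nu,\nu'$. Suppose that*
$$|h'''(\omega)(z,x,x)|\le\eta|z||x|^2\qquad(x\in N\cap N',\ z\in N\cup N'),$$
*where $\eta$ is sufficiently small. Then $\nu'=\pm\nu+O(\eta)$ and $|\nu\cdot\omega|\gg1$.*

*Proof.* Choose a unit vector $x\in N\cap N'\cap\omega^\perp$. The linear form $\ell=h'''(\omega)(\cdot,x,x)$ is bounded, and $|\ell(\omega)|\gg1$ by (1). Its restrictions to $N$ and $N'$ have norm at most $\eta$. So both hyperplanes make an angle $O(\eta)$ with $\ker\ell$. ∎

The hypothesis holds if $h'''(\omega)$ has norm at most $\eta$ on each of $N$ and $N'$. It also holds if $h'''(\omega)$ has norm at most $\eta$ on $N'\times N\times N$.

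**Lemma 10.** *Let $T^{-1/5}\le\eta\le1$.*

(a) *We have $G\ll\eta^{1/2}+\mathbb P_\omega(\kappa\le C\eta)^{1/2}$.*

(b) *If also $r\le\eta$, then either $G\ll\eta^{1/2}$, or there is a unit vector $\nu$ such that*
$$\|h'''(\omega)|_{\nu^\perp}\|\ll\eta\quad(\omega\in Y),\qquad|\nu\cdot x|\ll\eta^{1/2}|v|\quad(v=(x,y)\in E).\tag{12}$$

*Proof.* By (11) we may assume that $\eta$ is small. Put $s=\eta^5\ge1/T$.

*Step 1: reduction to a set of directions.* In (8), bound $s_1$ and $s_2$ below by $\sigma_1$ and $\sigma_2$. At least three further singular values are bounded below by $s_{d-1}$. Integrating in $t$ by Lemma 7(a) gives
$$G\ll\mathbb E_\omega\big[\sigma_1^{-1/2}(1+T^2\sigma_2)^{-1/2}\big].$$
Lemma 7(b) implies $\mathbb E_\omega[1_Z\sigma_1^{-1/2}]\ll\mathbb P_\omega(Z)^{1/2}$ for every measurable $Z\subset Y$. It follows that
$$G\ll\eta^{1/2}+\mathbb P_\omega(Z_0)^{1/2},\qquad Z_0=\{\sigma_2\le s,\ \sigma_1>\eta\}.$$

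Divide $Y$ into equal subcubes of side $\rho r$, with $\rho\asymp\eta^3$. Let $Z$ be the part of $Z_0$ lying in subcubes where $Z_0$ has density at least $\eta$. Then
$$G\ll\eta^{1/2}+\mathbb P_\omega(Z)^{1/2}.\tag{13}$$

For each $\omega\in Z$, choose $p=(t,\omega)$ with $s_2(p)\le s$. Let $E_p\subset E$ be the span of the last $d-1$ right singular vectors of $\Gamma_p$, so that $|\Gamma_pv|\le s|v|$ on $E_p$. The projection $(x,y)\mapsto x$ maps $E_p$ onto a hyperplane $N_p$ and changes lengths by bounded factors.

*Step 2: two directions in the same subcube.* Let $\omega,\omega'\in Z$ lie in the same subcube, with chosen points $p,p'$. The space $E_p\cap E_{p'}$ contains a unit vector with $x\perp\omega$, and $|(B_p-B_{p'})x|\le2s$. By (7), this forces $|t-t'|\ll\rho r$. Hence $\|B_p-B_{p'}\|\ll\rho$.

Every unit vector $v\in E_p$ therefore has $|\Gamma_{p'}v|\ll\rho$. As $s_1(p')>\eta$, it lies within $O(\rho/\eta)$ of $E_{p'}$. Now (9) gives, for unit vectors $x_1,x_2\in N_p$,
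$$|x_2\cdot(B_p-B_{p'})x_1|\ll s+\rho^2/\eta\ll\eta^5.$$
Put $\zeta=(\omega'/t'-\omega/t)/(\rho r)$, so that $|\zeta|\ll1$. By (1), (7) and Taylor's formula for $H$ at $\omega/t$,
$$|h'''(\omega)(\zeta,x_1,x_2)|\ll\eta^5/\rho+\rho r\ll\eta^2.\tag{14}$$

*Step 3: proof of (a).* Fix $\omega\in Z$ and vary $\omega'$ within its subcube. The vectors $(\omega'-\omega)/(\rho r)$ fill a bounded subset of $\Pi$ of measure at least $\eta$. So some $d-1$ of them have determinant $\gg\eta$. Indeed, if the determinant is chosen within a factor two of its supremum, Cramer's rule places the whole set in a parallelepiped of comparable volume.

Since $\zeta\equiv(\omega'-\omega)/(t'\rho r)$ modulo $\mathbb R\omega$, the corresponding vectors satisfy $|\zeta_1\wedge\dots\wedge\zeta_{d-1}|\gg\eta$. Let $N'$ be their span. Every unit vector of $N'$ is a combination of the $\zeta_i$ with coefficients $O(1/\eta)$. By (14), $h'''(\omega)$ has norm $O(\eta)$ on $N'\times N_p\times N_p$.

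Lemma 9 shows that $N'$ and $N_p$ make an angle $O(\eta)$. Therefore
$$\|h'''(\omega)|_{N_p}\|\ll\eta\qquad(\omega\in Z).\tag{15}$$
Together with (13), this proves (a).

*Step 4: proof of (b).* If $Z$ has diameter at most $\eta^{1/2}r$, then (13) gives $G\ll\eta^{1/2}$. Otherwise choose $\omega,\omega'\in Z$ with $|\omega-\omega'|>\eta^{1/2}r$. Let $\nu,\nu'$ be unit normals to $N_p,N_{p'}$.

Since $r\le\eta$, (15) shows that $h'''$ is $O(\eta)$ on both hyperplanes at every point of $Y$. This is the first part of (12). By Lemma 9, $\nu'=\pm\nu+O(\eta)$ and $|\nu\cdot\omega|\gg1$.

Put $b=H(\omega)(\omega'-\omega)$. Then $b\perp\omega$ and $|b|\gg\eta^{1/2}r$. So some unit vector $v=(x,y)\in E_p$ has $|x\cdot b|\gg\eta^{1/2}r$. By (1) and (7),
$$\omega'\cdot(B_p-B_{p'})x=\lambda W^2t\,(x\cdot b).$$
Hence $|\Gamma_{p'}v|\gg\eta^{1/2}$, and so $\operatorname{dist}(v,E_{p'})\gg\eta^{1/2}$.

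The functional $(x,y)\mapsto\nu\cdot x$ vanishes at $v$ and has norm $O(\eta)$ on $E_{p'}$. Its norm on $E=E_{p'}\oplus\mathbb Rv$ is therefore $O(\eta^{1/2})$. ∎

## 6. Proof of Theorem 5

All subgroups of $\mathbb Z^{2d}$ in this section are primitive, and $L+L'$ denotes the saturation of the sum. Let $L^\circ$ be the symplectic complement of $L$ in $\mathbb Z^{2d}$. At every $(W,p)$,
$$|L\cap L'|\,|L+L'|\le|L|\,|L'|,\qquad|L^\circ|=|L|.\tag{16}$$
The inequality is [EMM, Lemma 5.6]. The equality is the usual duality of covolumes in a unimodular lattice, since the Euclidean dual of a symplectic lattice is its image under $J(x,y)=(-y,x)$.

Let $\alpha_*(W,p)\geq1$ be the maximum of $|L|_{W,p}^{-1}$ over all $L$ of rank different from $d$. Integrals are over $\mathcal D$ unless indicated otherwise.

### 6.1. Estimates below the critical growth rate

**Lemma 11.** *Uniformly in $W$:*

(a) *if $d=4,5$, then $\int\alpha(W,p)^{1/2}\,dp\ll1$;*

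(b) *if $d=6$, then $\int\big(\alpha_*(W,p)^{1/2+c}+\alpha(W,p)^{1/3}\big)\,dp\ll1$;*

(c) *if $d\ge7$, then $\int\alpha_*(W,p)^{1/2}\,dp\ll W^{\mu-c}$.*

*Proof.* Take a small $\theta>0$. Put $\gamma=2$ if $d\le5$, and $\gamma=2+\theta/2$ if $d\ge6$. For $0\le k\le2d$ define
$$\gamma_k=\gamma-\theta(d-k)^2,\qquad\beta_k=1/\gamma_k.$$
For small $\theta$, all $\beta_k$ lie in $[0.45,0.55]$, and $\beta_k>1/2$ for $k\ne d$. We have $\beta_d=1/2$ if $d\le5$, and $\beta_d<1/2$ if $d\ge6$. Consequently, for small $\theta$,
$$\mu_*:=\max_{1\le k\le d}\mu_k(\beta_k)<\mu.$$
Put $f_L(W,p)=|L|_{W,p}^{-\beta_k}$, where $k$ is the rank of $L$. Let $F=\max_Lf_L\ge1$.

Fix $T$. There is $D=D(T)\geq1$ such that
$$D^{-1/2}\le f_L(TW,p)/f_L(W,p_Q)\le D^{1/2}$$
for all $L$, all $W$-cells $Q$ and all $p\in Q$. Write $F_Q=F(W,p_Q)$. For $p\in Q$, the maximum defining $F(TW,p)$ is then attained in the family
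$$\mathcal L_Q=\{L:f_L(W,p_Q)\ge F_Q/D\}.$$

Suppose that $L,L'\in\mathcal L_Q$ have ranks $k,k'$ and that neither contains the other. Let $j,j'$ be the ranks of $L\cap L'$ and $L+L'$. Then
$$\gamma_k+\gamma_{k'}-\gamma_j-\gamma_{j'}=2\theta(k-j)(k'-j)\ge2\theta.$$
On the other hand, (16) gives $(F_Q/D)^{\gamma_k+\gamma_{k'}}\le F_Q^{\gamma_j+\gamma_{j'}}$. Hence $F_Q^{2\theta}\le D^5$.

Thus, if $F_Q$ exceeds a constant depending on $T$, the family $\mathcal L_Q$ is a chain and does not contain $0$. By (16), $f_{L^\circ}=f_L$, so the chain is closed under $L\mapsto L^\circ$. Its members of rank at most $d$ therefore satisfy $L\subset L^\circ$, that is, they are isotropic. There are at most $d$ of them, and they suffice to compute $F(TW,p)$.

Apply Lemma 8 to these subgroups. Including the case of bounded $F_Q$, we obtain
$$\mathbb E\,F(TW,p)\le CT^{\mu_*}F_Q+C_T,$$
where $C$ is independent of $T$. Since $F_Q\asymp F(W,p)$ on $Q$, summing over cells gives
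$$\int F(TW,p)\,dp\le C'T^{\mu_*}\int F(W,p)\,dp+C_T'.$$

Fix a large $T$ and iterate, starting from (6). If $d\le6$, then $\mu_*<0$ and $\int F(W,p)\,dp\ll1$. If $d\ge7$, we get $\int F(W,p)\,dp\ll W^{\mu-c}$. The lemma follows because $F\ge\alpha^{\beta_d}$ and $F\ge\alpha_*^{\beta_{d-1}}$. ∎

This proves Theorem 5 for $d=4,5$. From now on $d\ge6$.

### 6.2. The first scale at which a Lagrangian dominates

Call a subgroup $L$ of rank $d$ *dominant* at $(W,p)$ if $|L|_{W,p}\,\alpha_*(W,p)<1$. By (16), distinct subgroups of rank $d$ satisfy $|L||L'|\ge\alpha_*^{-2}$. So a dominant subgroup is unique. It then equals $L^\circ$, and is Lagrangian.

Choose $C_1\ge1$ so that $|L|_{W,p}\,\alpha_*(W,p)$ varies by a factor at most $C_1$ on any $W$-cell. Suppose that $\alpha(V,p)>C_1\alpha_*(V,p)$, and let $L$ attain $\alpha(V,p)$. Then $L$ has rank $d$. Let $W\le V$ be the first dyadic scale at which
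$$|L|_{W,p}\,\alpha_*(W,p)<1/C_1.$$
Let $Q$ be the $W$-cell containing $p$. Then $L$ is dominant at $(W,p_Q)$. Moreover, for a fixed constant $C_2$,
$$|L|_{W,p_Q}^{-1}\le C_2\,\alpha_*(W,p_Q).\tag{17}$$
This follows from the minimality of $W$ if $W>1$, and from (6) if $W=1$.

Call a $W$-cell $Q$ *marked* if there is a dominant subgroup $L_Q$ at $(W,p_Q)$ satisfying (17). We have shown that
$$\alpha(V,p)^{1/2}\ll\alpha_*(V,p)^{1/2}+\sum_{W\le V}\ \sum_{\text{marked }W\text{-cells }Q}1_Q(p)\,|L_Q|_{V,p}^{-1/2}.$$
Let $G_Q$ be the quantity (11) for $L_Q$, with $T=V/W$. Integrating and using (17), we obtain
$$\int\alpha(V,p)^{1/2}\,dp\ll\int\alpha_*(V,p)^{1/2}\,dp+\sum_{W\le V}(V/W)^\mu J_W,\tag{18}$$
where
$$J_W=\sum_{\text{marked }W\text{-cells }Q}G_Q\int_Q\alpha_*(W,p)^{1/2}\,dp.$$

### 6.3. Dimension at least seven

By (11) and Lemma 11(c), $W^{-\mu}J_W\ll W^{-c}$. So (18) is $O(V^\mu)$, as required.

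For the stronger bound, write $\epsilon=\epsilon(V)$ and assume that $V$ is large. If $W\le\epsilon^{-1/12}$, then $W\le V^{1/2}$, so Lemma 10(a) applies with $\eta=V^{-1/10}$. Together with (6) and the Cauchy–Schwarz inequality, it gives
$$J_W\ll W^{d/2}\sum_Q|Q|\,G_Q\ll W^{d/2}\epsilon^{1/2}.$$
Since $d/2-\mu=3$, these scales contribute $O(V^\mu\epsilon^{1/4})$ to (18). The larger scales contribute $O(V^\mu\epsilon^{c/12})$. The first term of (18) is $O(V^{\mu-c})$, and $V^{-1/20}\le\epsilon$. This proves Theorem 5 for $d\ge7$.

### 6.4. Dimension six

Here $\mu=0$. The immediate bound $J_W\ll1$ would lose a logarithm in (18). It suffices to prove
$$J_W\ll\eta^c,\qquad\eta=\min(W,V/W)^{-1/5},\tag{19}$$
and we may assume that $\eta$ is small.

We use the following case of the nondivergence theorem of Kleinbock and Margulis [KM, Theorem 5.2 and Proposition 3.2].

> Let $g:\mathbb R\to GL_n(\mathbb R)$ have entries of degree at most one, and let $0<\varrho\le1/n$. Suppose that $\sup_{0\le\tau\le1}\operatorname{covol}(g(\tau)L)\ge\varrho$ for every primitive $L\subset\mathbb Z^n$. Then the set of $\tau\in[0,1]$ for which $g(\tau)\mathbb Z^n$ has a nonzero vector shorter than $\delta$ has measure $O_n((\delta/\varrho)^{1/n})$.

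Since $r\le W^{-2}\le\eta$, Lemma 10(b) applies. By Lemma 11(b), the marked cells with $G_Q\ll\eta^{1/2}$ contribute $O(\eta^{1/2})$ to $J_W$. Let $\mathcal B$ be the union of the other marked cells. Each of them satisfies (12). By Hölder's inequality and Lemma 11(b), (19) will follow from
$$|\mathcal B|\ll\eta^c.\tag{20}$$

*Coordinates along a ray.* Fix $\omega$ for which $\mathcal B_\omega=\{t:(t,\omega)\in\mathcal B\}$ is nonempty. By Lemma 9, the vectors $\nu$ of all the cells in $\mathcal B$ that meet this ray agree up to sign and an error $O(\eta)$. Fix one such $\nu$. It satisfies $|\nu\cdot\omega|\gg1$.

The maps $u(B_p)$ and their inverses are bounded and do not change $x$. Hence, for every $t\in\mathcal B_\omega$, the lattice $\Lambda(W,(t,\omega))$ has a Lagrangian subgroup of covolume $O(1)$ on whose span $|\nu\cdot x|\ll\eta^{1/2}|v|$.

Let $U$ be the matrix whose first five columns form an $H(\omega)$-orthonormal basis of $\nu^\perp$ and whose last column is $\omega$. The symplectic map $\Psi(x,y)=(U^{-1}x,U^{\mathsf T}y)$ and its inverse are bounded. It commutes with every $g_T$, and
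$$\Psi u(sH(\omega))\Psi^{-1}=u(sH_0),\qquad H_0=\operatorname{diag}(1,1,1,1,1,0).$$
After applying $\Psi$, the Lagrangian above spans a space $E'$ on which $|x_6|\ll\eta^{1/2}|v|$. The Euclidean orthogonal complement of $E'$ is $JE'$. Therefore $(0,e_6)$ lies within $O(\eta^{1/2})$ of $E'$.

*Producing a short vector.* Choose a power of two $S\asymp\eta^{-1/4}$ with $S\le W$. Let $D_S$ multiply $x_6$ by $S$ and $y_6$ by $1/S$, and fix the other coordinates. Then $D_S$ has norm $O(1)$ on $E'$. It sends some unit vector of $E'$ to a vector of length
$$O(S^{-1}+S\eta^{1/2})=O(S^{-1}).$$
So it multiplies volume on $E'$ by $O(1/S)$. By Minkowski's theorem, for every $t\in\mathcal B_\omega$,
$$D_S\Psi\Lambda(W,(t,\omega))\ \text{ has a nonzero vector of length }O(S^{-1/6}).\tag{21}$$

*Short vectors are rare.* Put $W_0=W/S$ and $r_0=r(W_0)$. Let $I_0=[t_0,t_0+r_0]$ be a dyadic subinterval of $[1,2]$. For $t=t_0+r_0\tau$, the lattice in (21) equals
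$$D_Sg_S\,u(b\tau H_0)\,\Psi\Lambda(W_0,(t_0,\omega)),\qquad b=\lambda W_0^2r_0\in(\tfrac12,1].$$

Let $SL_2(\mathbb R)$ act in the standard way on each pair $(x_i,y_i)$ with $i\le5$, and trivially on $(x_6,y_6)$. Then $D_Sg_S$ and $u(b\tau H_0)$ are the images of
$$\begin{pmatrix}S^{-1}&0\\0&S\end{pmatrix}\quad\text{and}\quad\begin{pmatrix}1&0\\b\tau&1\end{pmatrix}.$$
Consequently, every $w$ in the exterior algebra of $\mathbb R^{12}$ satisfies
$$\sup_{0\le\tau\le1}|D_Sg_Su(b\tau H_0)w|\gg|w|.$$
To see this, decompose the exterior algebra into irreducible representations, with weight bases. In each summand, consider the coordinate of $u(b\tau H_0)w$ along the vector fixed by the unipotent group. It is a polynomial in $b\tau$ whose coefficients are fixed nonzero multiples of all the coordinates of $w$ in that summand. The map $D_Sg_S$ multiplies this coordinate by a nonnegative power of $S$.

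The nondivergence theorem therefore applies with $n=12$ and $\varrho=c/\alpha(W_0,(t_0,\omega))$. By (21),
$$|\mathcal B_\omega\cap I_0|\ll|I_0|\big(S^{-1/6}\alpha(W_0,(t_0,\omega))\big)^{1/12}\ll S^{-1/72}\int_{I_0}\alpha(W_0,(t,\omega))^{1/12}\,dt.$$
Sum over $I_0$ and integrate over $\omega$. Lemma 11(b) gives $|\mathcal B|\ll S^{-1/72}$. This proves (20), hence (19), and completes the proof of Theorem 5. ∎
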